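\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathbf d}

\begin{document}

\title[Surgery below the entropy of minimal cones]{Mean Curvature Flow with Surgery below the Entropy of Minimal Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, we construct a mean curvature flow with surgery for all closed embedded hypersurfaces whose entropy is less than the least density of a nonflat minimal hypercone. No convexity is assumed, and the entropy bound is preserved. The surgeries are performed by nondegenerate cylindrical singularities, and all other singularities are avoided by finitely many small isotopies at uniformly chosen scales. As an application we determine the isotopy classes that occur in this entropy range, together with the least entropy of each.
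\end{abstract}

\maketitle

\section{Introduction.}

The entropy $\lambda(M)$ of a hypersurface $M^n\subset\R^{n+1}$, defined by Colding and Minicozzi \cite{CM}, is the supremum of its Gaussian areas over all centers and scales. It does not increase under mean curvature flow, so an entropy bound restricts the singularities that can form. By Stone \cite{St}, the numbers
\[
\Lambda_k=\lambda(S^k\times\R^{n-k})=|S^k|\Big(\frac{k}{2\pi e}\Big)^{k/2}
\]
satisfy $2>\Lambda_1>\Lambda_2>\dots\to\sqrt2$.

Mramor and Wang \cite{MW} constructed a flow with surgery, preserving the entropy bound, for mean convex hypersurfaces with $\lambda(M)<\Lambda_{n-2}$. For mean convex hypersurfaces the entropy bound has since been removed by Sz\'ekelyhidi \cite{Sz}; see also \cite{BSW,DHS}. In his flow with surgery the hypersurface is adjusted finitely often by small isotopies, and the topology changes at nondegenerate cylindrical singularities. Our flow is of the same kind.

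Without mean convexity, much less is known. Chodosh, Mantoulidis and Schulze \cite{CMS}, continuing their work with Choi \cite{CCMS}, showed that generic flows have only cylindrical singularities if $n\le4$ and $\lambda\le2$, or if $n=5$ and $\lambda\le\Lambda_1$. With the surgery of Daniels-Holgate \cite{DH}, this removes mean convexity from \cite{MW} for generic data when $n\le5$. For $n\ge6$ their theorem is conditional on a hypothesis about self-shrinkers. The obstacle is a possible singularity $\Sigma_0\times\R^m$ with $\Sigma_0$ not round and $m\ge3$.

In this article we remove mean convexity in all dimensions, and we raise the entropy bound. Let $\Theta_n$ be the infimum of $2$ and the densities of the nonflat minimal cones $C^k\subset\R^{k+1}$, $3\le k\le n$, with smooth embedded link. The cone over the minimal Clifford product $S^p\times S^q$ has density $\Lambda_p\Lambda_q/\Lambda_{p+q}$. By the Solomon--Yau conjecture, proved in the recent preprint \cite{OA}, a Clifford product has the least volume among the closed minimal hypersurfaces of a sphere that are not totally geodesic. Hence for $n\ge3$
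\begin{equation}\label{theta}
\Theta_n=\min_{\substack{p,q\ge1\\ p+q\le n-1}}\frac{\Lambda_p\Lambda_q}{\Lambda_{p+q}}>\Lambda_{\lfloor (n-1)/2\rfloor}\ge\Lambda_{n-2}.
\end{equation}
This is our only use of \cite{OA}. The terminology in the main theorem is recalled in Section 2; spheres count as cylinders.

\begin{thm}\label{main}
Let $n\ge2$, $\Pi_0<\Theta_n$ and $\gamma,\e>0$. There are constants $r_*$ and $H_{can}$, depending only on these, such that every closed embedded $M\subset\R^{n+1}$ with $\lambda(M)\le\Pi_0$ and $|A|\le\gamma$ is the initial slice of a flow $M_t$ that becomes empty in finite time and has the following properties.
\begin{enumerate}
\item It is a Brakke flow, except that at finitely many times in $r_*^2\Z$ the slice is moved by a diffeomorphism $\Phi$ of $\R^{n+1}$. This is the identity outside finitely many balls in which the slice is smooth. Each ball has radius $r\le\e/\gamma$, and on it $|D^l(\Phi-\mathrm{id})|\le\e r^{1-l}$ for $0\le l\le1/\e$.
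\item $\lambda(M_t)\le\lambda(M)+\e$ for all $t$.
\item Every singularity is cylindrical, and every regular point with $|A|\ge H_{can}$ has an $\e$-canonical neighborhood.
\end{enumerate}
If we also allow arbitrarily $C^2$-small perturbations at the times in $r_*^2\Z$, we obtain a flow with surgery. It satisfies (2), is smooth at those times, becomes empty in finite time, and has only finitely many singular points, each spherical or nondegenerate cylindrical.
\end{thm}

By (2), a surgery along $S^k\times\R^{n-k}$ occurs only if $\Lambda_k\le\lambda(M)+\e$. In the range of \cite{MW} only spheres and necks occur. The following consequence was known for mean convex $M$ with $\lambda(M)<\Lambda_{n-2}$ \cite{MW}, and for $n\le5$ \cite{CMS}.

\begin{cor}\label{necks}
Let $n\ge3$ and let $M\subset\R^{n+1}$ be closed, connected and embedded, with $\lambda(M)\le\Lambda_{n-2}$. Then $M$ is either smoothly isotopic to the round sphere or diffeomorphic to a connected sum of copies of $S^{n-1}\times S^1$.
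\end{cor}

More generally, let $h(M)$ be the least $h\le n-1$ such that $M$ can be built from the empty set by isotopies and by attaching embedded handles of index at most $h$, on either side. If there is no such $h$, put $h(M)=n$ and $\Lambda_0=2$. Let $\lambda_{\inf}(M)$ be the infimum of the entropy over the isotopy class of $M$. The topological information given by Theorem \ref{main} is sharp:

\begin{thm}\label{iso}
For every closed embedded $M\subset\R^{n+1}$, $n\ge2$,
\[
\min\{\lambda_{\inf}(M),\Theta_n\}=\min\{\Lambda_{n-h(M)},\Theta_n\}.
\]
\end{thm}

The proof of Theorem \ref{main} rests on a count. A noncylindrical shrinker $\Sigma_0\times\R^m$ has $m+1$ unstable modes that do not come from translations or dilations, while its center can move in only $m$ directions. We use this to show that most small perturbations lower the Gaussian area at all nearby centers at once. The Lov\'asz local lemma then lets us choose the perturbations everywhere simultaneously.

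Perturbing an unstable shrinker during the flow is the idea behind the piecewise flow of \cite{CM}, and iterating a density drop is the strategy of \cite{CCMS,CMS}. A count of parameters against centers is used for degenerate cylinders in \cite{Sz}. The passage from local to global is in the spirit of Donaldson's estimated transversality \cite{Do}.

Section 2 collects background. Theorem \ref{main} is proved in Section 3, and its applications in Section 4. Section 5 states what remains open, and the appendix bounds the entropy of round cones.

\section{Preliminaries.}

Fix $\Pi$ with $\max\{\Pi_0,\Lambda_n\}<\Pi<\Theta_n$. Constants $c,C$ depend only on $n$ and $\Pi$ unless we say otherwise.

\subsection{Brakke flows and the monotonicity formula}
A \emph{Brakke flow} $\mu_t$ always means an integral, unit-regular flow that is cyclic mod $2$. Such a flow exists from every closed embedded hypersurface, and the class is compact under an entropy bound; see \cite{Il,W1,W2,CMS}. A spacetime point is \emph{regular} if nearby the flow is empty, or smooth with multiplicity one. For a \emph{center} $X=(y,t_0)$ and $\tau=t_0-t>0$ put
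\[
\rho_X=(4\pi\tau)^{-n/2}e^{-|x-y|^2/4\tau},\qquad F_X(t)=\int\rho_X\,d\mu_t,\qquad \phi_X=\vec H+\frac{(x-y)^\perp}{2\tau}.
\]
Thus $\lambda(\mu_t)=\sup_XF_X(t)$. Huisken's formula \cite{Hu} says that
\[
F_X(t_2)+\cD_X(t_1,t_2)\le F_X(t_1),\qquad \cD_X(t_1,t_2)=\int_{t_1}^{t_2}\!\!\int|\phi_X|^2\rho_X\,d\mu_t\,dt .
\]
On the regular part, $\vec H=-H\nu$ and $\phi_X=-S_X\nu/2\tau$, where (see \cite{Sm})
\begin{equation}\label{S}
S_X=2\tau H-\langle x-y,\nu\rangle,\qquad(\partial_t-\Delta-|A|^2)S_X=0 .
\end{equation}
It will be important that $S_X$ is an affine function of $X$.

Write $P(X,\theta)=B(y,\theta)\times(t_0-\theta^2,t_0+\theta^2)$. White's local regularity theorem \cite{W1} bounds the curvature inside a parabolic ball in which all Gaussian ratios are at most $1+\e(n)$. Together with pseudolocality \cite{CY}, it shows that a flow stays smooth for a definite time near a smooth piece of its initial slice, with estimates up to the initial time.

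\subsection{Cylindrical singularities and surgery}
Let $\cC_k$, $1\le k\le n$, be the set of rotations of $S^k(\sqrt{2k})\times\R^{n-k}$. A singularity is \emph{cylindrical} if one of its tangent flows is generated by an element of some $\cC_k$, with multiplicity one.

\begin{thm}[Bamler--Lai {\cite[Theorem 1.2]{BL}}, with \cite{CM2}]\label{BL}
A Brakke flow on $(-\infty,0)$ whose tangent flows at $-\infty$ are multiplicity one cylinders is the restriction of a shrinking cylinder, an ancient oval, a bowl or a flying wing, possibly times a Euclidean factor.
\end{thm}

We call these the \emph{model flows}. They are convex and have $H>0$. They are singular only when they become extinct, and those singularities are cylindrical. A point has an \emph{$\e$-canonical neighborhood} if, after rescaling to make $|H|=1$ there, the flow is $\e$-close to a model flow in $C^{[1/\e]}$ on $B_{1/\e}\times[-1/\e,0]$. For nondegenerate cylindrical singularities see \cite{SWX}. They are isolated, and the flow performs a surgery at each of them.

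\begin{thm}[Daniels-Holgate--Hershkovits--Sz\'ekelyhidi]\label{DHS}
Suppose the flow of a closed embedded hypersurface has only cylindrical singularities on $[0,T]$. After an arbitrarily $C^2$-small perturbation of the initial slice, it has finitely many singular points on $[0,T]$, all spherical or nondegenerate, and it is smooth at time $T$.
\end{thm}

This is \cite[Theorem 1]{DHS}, which we use on a finite time interval, slightly longer than $[0,T]$, on which the singularities are still cylindrical by \cite{BL}. Smoothness at time $T$ is then arranged by a small time translation.

Let $N$ be a closed embedded hypersurface and let $D$ be an embedded $h$-disc that meets $N$ transversally, exactly along $\partial D$. To \emph{attach an $h$-handle} to $N$ is to replace a neighborhood $\partial D\times B^{n+1-h}$ of $\partial D$ in $N$ by the tube $D\times S^{n-h}$, and to round the corners. For $h=0$ this adds a small sphere.

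\begin{thm}[Bamler--Schulze--Wang \cite{BSW}]\label{BSW}
Suppose a compact Brakke flow on $[0,T]$ is smooth at times $0$ and $T$, and its singularities are cylindrical with at most $h$ Euclidean directions. Then the initial slice is obtained from the final one by isotopies and by attaching handles of index at most $h$.
\end{thm}

Indeed, their theorem gives a smooth embedded cobordism in $\R^{n+1}\times[0,T]$ on which time is a Morse function with all indices at least $n+1-h$.

\subsection{Self-shrinkers of entropy less than $\Theta_n$}
Let $\cS$ be the set of nonzero cyclic integral varifolds with $\vec H+x^\perp/2=0$ and entropy at most $\Pi$. On a shrinker, $L^2$ refers to the weight $(4\pi)^{-n/2}e^{-|x|^2/4}$, and
\[
L=\Delta-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12,\qquad LH=H,\qquad L\langle e,\nu\rangle=\tfrac12\langle e,\nu\rangle .
\]

\begin{lem}\label{shr}
\begin{enumerate}
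\item The elements of $\cS$ are smooth, connected and embedded, with multiplicity one. In the $C^\infty_{loc}$ topology, $\cS$ is a disjoint union of compact sets: the hyperplanes, the sets $\cC_k$ with $\Lambda_k\le\Pi$, and the set $\cN$ of all other elements.
\item On each $\Sigma\in\cS$, the operator $L$ is essentially self-adjoint on $C_c^\infty$.
\item On each $\Sigma\in\cN$ there is $f\in C_c^\infty$ with $\langle Lf,f\rangle>\|f\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A singular element would have an iterated tangent cone $C^k\times\R^{n-k}$, where $k\ge3$ and $C^k$ is nonflat with smooth link; see \cite[Section 2]{CMS}. This contradicts $\Pi<\Theta_n$. Each component has Gaussian area at least $1$, so there is only one. Allard's theorems give compactness and isolate the hyperplanes. The cylinders are isolated by \cite{CIM}.

(2) We claim that $|A|\le C(1+|x|)$. Otherwise, since $|H|\le|x|/2$, point selection and rescaling give a complete nonflat minimal hypersurface of entropy at most $\Pi$. Its tangent cones at infinity lie in $\cS$, so they are multiplicity one hyperplanes. This contradicts the monotonicity formula.

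Suppose now that $f\in L^2$ and $Lf=\pm if$. Let $\chi_R$ be a standard cutoff of $B_R$ in $B_{2R}$. Testing the equation with $\chi_R^2(1+|x|^2)^{-1}\bar f$ and using the claim gives $|\nabla f|/(1+|x|)\in L^2$. Testing with $\chi_R\bar f$ and taking imaginary parts gives, in the weighted measure,
\[
\int\chi_R|f|^2\le C\int_{|x|\ge R}|f|\,\frac{|\nabla f|}{1+|x|}\longrightarrow0 .
\]
Hence $f=0$. (This is the usual proof of Sears' criterion.)

(3) By \cite[Theorem 0.17]{CM}, $H$ changes sign, and then \cite[Section 9]{CM} gives the claim.
\end{proof}

Fix $\e_0>0$ such that every nonflat element of $\cS$ has entropy at least $1+10\e_0$, and White's theorem applies to Gaussian ratios at most $1+10\e_0$. Every closed hypersurface develops a singularity, so we also have $\lambda(M)\ge1+10\e_0$.

\section{Proof of Theorem 1.1.}

By scaling we take $\gamma=1$, and we assume $\e\le\Pi-\Pi_0$. We will define adjustments of relative size $\eta$, depending on certain labels, and show two things:
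\begin{enumerate}
\item while passing from one scale to the next, the adjustments raise a Gaussian area by at most $C\eta^2$;
\item for suitable labels, the Gaussian area in fact drops by $\eta^2$, unless the flow is close to a plane or a cylinder.
\end{enumerate}
The parameters are a large integer $N=N(n,\Pi)$ and a negative power $\eta$ of $2$, which is small depending on $n,\Pi,N,\e$.

\subsection{Construction of the adjustments}
Write $\Sigma\in\cN$ as $\Sigma_0\times V$, where $V=\{e:\langle e,\nu\rangle\equiv0\}$, and let $m=\dim V$. Let $h_0=1$, and let $h_1,\dots,h_m$ be orthonormal linear coordinates on $V$. If $L_0$ is the operator of $\Sigma_0$, then
\[
L(vh_\beta)=\big((L_0-d_\beta)v\big)h_\beta,\qquad d_0=0,\quad d_1=\dots=d_m=\tfrac12 .
\]
For a function $g$ on $y+\sqrt\tau\,\Sigma$, define a function on $\Sigma$ by $g^y(p)=\tau^{-1/2}g(y+\sqrt\tau p)$. Let $Q=[0,1]^{n+1}$.

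\begin{lem}\label{fields}
There are constants $R\ge n+1$, $b$, $c>0$ and vector fields $Y_1,\dots,Y_K\in C_c^\infty(B_R)$ with the following property. Let $\Sigma\in\cN$, $y\in Q$ and $\tau\in[1,2]$. Then there are indices $l_0,\dots,l_m$, and a function $v$ with $\|v\|\le1$ in the spectral subspace of $L_0$ for $(1,b]$, such that for every $y'\in Q\cap(y+V)$ the matrix
\[
\Big(\big\langle L\big(\langle Y_{l_\alpha},\nu\rangle^{y'}\big),\,vh_\beta\big\rangle\Big)_{0\le\alpha,\beta\le m}
\]
has all singular values at least $c$.
\end{lem}

\begin{proof}
Apply Lemma \ref{shr}(3) to $\Sigma_0$, and use compactness in each dimension. We obtain $f$ on $\Sigma_0$ with $\|f\|\le1$ and $\langle(L_0-1)f,f\rangle\ge2\kappa>0$, where $\kappa$, the support of $f$ and the derivatives of $f$ are uniformly controlled. Let $v$ be the spectral projection of $f$ to $(1,b]$. The spectrum above $b$ contributes at most $\|L_0f\|^2/b$ to $\langle(L_0-1)f,f\rangle$. So for a uniform $b$ we have $\langle f,(L_0-d_\beta)v\rangle\ge\kappa$.

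Let $\chi$ be a cutoff on $V$, and define $u_\alpha$ by $u_\alpha^y=f\chi h_\alpha$. With $\zeta'=(y'-y)/\sqrt\tau$,
\[
\langle Lu_\alpha^{y'},vh_\beta\rangle=\langle f,(L_0-d_\beta)v\rangle\int_V(\chi h_\alpha)(\zeta+\zeta')\,h_\beta(\zeta)\,\frac{e^{-|\zeta|^2/4}}{(4\pi)^{m/2}}\,d\zeta .
\]
For $\chi\equiv1$ the integrals form a triangular matrix with bounded entries and diagonal $(1,2,\dots,2)$. Hence the matrix is uniformly invertible once $\chi=1$ on a large fixed ball.

Extend the fields $u_\alpha\nu$ to ambient vector fields, supported in a fixed ball and uniformly bounded in $C^3$. Replacing a field $Y$ by $Y'$ changes the entries by at most $C\|Y-Y'\|_{C^2}$. So we may take for the $Y_l$ a sufficiently fine finite $C^2$-net in the set of all these extensions.
\end{proof}

Put $r_j=\eta^j$, $J=\eta^{-2}+2$, $r_*=r_J$ and $H_{can}=1/r_{J+1}$. A \emph{cell} is a triple $(q,t,r)$ with $r\in\{r_1,\dots,r_J\}$, $q\in r\Z^{n+1}$ and $0<t\in r^2\Z$. Its \emph{support} is $\bar B(q,Rr)\times\{t\}$. Each cell receives a \emph{label} $\omega\in\Omega=\{1/N,2/N,\dots,1\}^K$.

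Each cell also has a \emph{weight} $a\in[0,1]$, determined by the flow up to the slice at time $t$ before adjustment, which we denote by $t^-$. To define it, rescale the cell to $(0,0,1)$. Consider the flows
\begin{equation}\label{mod}
t\mapsto y+\sqrt{t_0-t}\,\Sigma,\qquad\Sigma\in\cN,\quad(y,t_0)\in Q\times[1,2].
\end{equation}
By compactness and analyticity there are $C_0,c_0>0$ such that, for $t\in[-\frac12,0]$, they all satisfy $|A|\le C_0$ in $B_{50R}$ and $\iint_{B_{2R}}H^2\ge2c_0$. Let $\chi_1$ cut off $B_{40R}$ in $B_{50R}$, let $\chi_2$ cut off $B_{2R}$ in $B_{3R}$, and let $[s]=\min\{1,\max\{0,s\}\}$. Set
\[
a=\Big[2-\frac{\sup\chi_1|A|}{C_0}\Big]\,\Big[\frac1{c_0}\iint\chi_2H^2-1\Big]\,\Big[\frac1{\e_0}\Big(\max_{X\in Q\times[1,2]}F_X(0^-)-1\Big)-6\Big].
\]
Here the supremum and the integral run over $t\in[-\frac12,0^-]$, and $|A|=\infty$ at singular points. The weight is continuous under locally smooth convergence with bounded entropy, and it equals $1$ for the flows \eqref{mod}. A cell is \emph{active} if $a>0$. The \emph{adjustment} at time $t$ is
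\[
\Phi_t(x)=x+\eta\sum_{\text{cells at time }t}a\,r\sum_{l=1}^K\omega_lY_l\Big(\frac{x-q}r\Big).
\]

\begin{defn}
An adjusted flow is a compactly supported family $\mu_t$, $0\le t\le T$, of entropy at most $\Pi$, which starts from a hypersurface $M$ as in Theorem \ref{main} and is a Brakke flow away from the supports of its active cells. Near the support of an active cell at time $t$, it is smooth up to time $t$ from both sides, and the slice at $t$ is the image of the slice at $t^-$ under $\Phi_t$. The flow may also end at $T^-$.
\end{defn}

For small $\eta$, an active cell $(q,t,r)$ has the following properties.
\begin{enumerate}
\item[(A1)] In $B(q,39Rr)\times[t-r^2/2,t^-]$ the flow is a smooth mean curvature flow with $|A|\le2C_0/r$.
\item[(A2)] $\iint_{U}H^2\ge c_0r^n$, where $U=B(q,3Rr)\times(t-r^2/2,t)$.
\item[(A3)] $F_X(t^-)>1+6\e_0$ for some $X\in P((q,t),Cr)$.
\end{enumerate}
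In (A1) no adjustment intervenes: cells of scale at least $r$ do not occur at the intermediate times, and smaller active cells are excluded by the curvature bound and (A2). For the same reason, active cells of different scales have disjoint supports and disjoint sets $U$. Thus the sets $U$ have bounded overlap, and $\Phi_t$ is a diffeomorphism as in Theorem \ref{main}(1), with $|D\Phi_t-I|\le C\eta$.

The flow of $M$ has $|A|\le2$ up to a time $T_0(n)$, so no cell is active until then. We therefore consider only centers with $t_0>T_0$.

\subsection{Estimation of Gaussian areas across adjustments}
Fix a center $X=(y,t_0)$. Put $s_0=0$, and for $1\le j\le J$ define $s_j\in r_j^2\Z$ by
\[
2r_j^2<t_0-s_j\le3r_j^2 .
\]
\emph{Stage $j$} of $X$ is the interval $(s_j,s_{j+1}]$ if $j<J$, and $(s_J,t_0)$ if $j=J$. Its \emph{marks} are the times in $[s_j,s_{j+1}]\cap r_{j+1}^2\Z$ if $j<J$, and all times in $[s_J,t_0)$ if $j=J$.

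There is $\tau_0\in(0,\frac14)$ with the following property. For an active cell $(q,t,r)$, a Gaussian centered in $B(q,37Rr)$ with $\tau\le2\tau_0r^2$ has integral at most $1+\e_0$ on every slice with time in $[t-r^2/2,t]$, before or after adjustment. Indeed, as $\tau/r^2\to0$ the rescaled slices tend to a union of hyperplanes, and there is at most one since $\Pi<2$.

Call a time $t<t_0$ \emph{flat} for $X$ if some active cell $(q,t,r)$ has $|q-y|\le36Rr$ and $t_0-t<\tau_0r^2$. A flat time is a mark, and at it $F_X\le1+\e_0$.

\begin{lem}\label{jump}
Let $t_1$ be a mark of stage $j$, let $t_2>t_1$ lie in stage $j$, and suppose $(t_1,t_2]$ contains no flat time. Then
\[
\sum_{t_1<t\le t_2}|F_X(t)-F_X(t^-)|\le\tfrac12\cD_X(t_1,t_2)+C\eta .
\]
If $t_1=s_j$, then $C\eta$ can be replaced by $C\eta^2$.
\end{lem}

\begin{proof}
Consider an active cell $(q,t,r)$ and rescale so that $r=1$. Put $\tau=t_0-t$, $d=|q-y|$ and $p=1+(1+d)/\tau$. Let $\rho^+$ be the supremum of $\rho_X(\cdot,t)$ on $B(q,3R)$, let $\rho^-$ be the infimum of $\rho_X$ on $U$, and let $\cD_U=\iint_U|\phi_X|^2\rho_X$.

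The first variation of $F_X$ along a field $Z$ is $-\int\langle\phi_X,Z\rangle\rho_X$. By Taylor's formula, the jump at time $t$ is at most the sum, over the active cells, of
\[
\iota=C\rho^+\Big(\eta\sup_{B(q,R)}|\phi_X(\cdot,t^-)|+\eta^2p^2\Big).
\]
By (A1), $|\phi_X|\le Cp$. By (A1) and the interior estimate for \eqref{S}, also $\sup|\phi_X|^2\le Cp^2\cD_U/\rho^-$. Thus for any $\beta>0$
\begin{equation}\label{two}
\iota\le C\eta p^2\rho^+\qquad\text{and}\qquad\iota\le\beta\cD_U+C_\beta\eta^2p^2(\rho^+)^2/\rho^- .
\end{equation}
Fix $\beta$ so that $1/2\beta$ bounds the overlap of the sets $U$.

Suppose first that $1+d\le c_1\tau$, where $c_1<\frac13$ is small. Then $\rho^+\le2\rho^-$ and $|\phi_X-\vec H|\le Cc_1$ on $U$. By (A2), $\cD_U\ge c\rho^+$, so $\iota\le\beta\cD_U$ for small $\eta$.

Suppose next that $1+d>c_1\tau$. We claim that
\begin{equation}\label{tail}
p^2\rho^+\le p^2(\rho^+)^2/\rho^-\le Ce^{-c(d+\tau+1/\tau)} .
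\end{equation}
If $d\le36R$, then $\tau_0\le\tau\le C$ because $t$ is not flat, and the claim is clear. If $d>36R$, then $2(d-3R)^2-(d+3R)^2\ge d^2/2$, so
\[
(\rho^+)^2/\rho^-\le C\tau^{-n}(1+\tau)^{n/2}e^{-d^2/8\tau}.
\]
The claim follows because $d^2/\tau\ge c(d+\tau+1/\tau)$.

We now sum over the cells of scale $r_i$. If $i>j$, then $U$ lies between the times $t_1$ and $t_2$, and the rescaled values of $\tau$ are spaced by $1$ and exceed $\eta^{-2(i-j-1)}$. Use the second bound in \eqref{two}. By \eqref{tail}, the terms other than $\beta\cD_U$ add up, over all $i>j$, to at most $C\eta^2$.

If $i<j$, there is at most one time, and $\tau\le3\eta^{2(j-i)}$. The first bound in \eqref{two} gives at most $C\eta^2$ over all $i<j$. If $i=j$, there are at most two times, with $\tau\le3$, and the first bound gives $C\eta$. When $t_1=s_j$ the sets $U$ of scale $r_j$ lie after $t_1$, so we can use the second bound instead.
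\end{proof}

Restarting at the last flat time, if there is one, we see that for every mark $t_1$ and every later time $t$ in the same stage,
\begin{equation}\label{crude}
F_X(t^-),\ F_X(t)\le\max\{F_X(t_1),1+\e_0\}+C\eta .
\end{equation}
For $1\le j<J$, call stage $j$ \emph{slow} if
\[
F_X(s_{j+1})\ge F_X(s_j)-\eta^2\qquad\text{and}\qquad F_X(s_{j+1})\ge1+2\e_0 .
\]
By \eqref{crude} a slow stage contains no flat time. Lemma \ref{jump} and Huisken's formula then give
\begin{equation}\label{slow}
\cD_X(s_j,s_{j+1})\le C\eta^2,\qquad\operatorname*{osc}_{[s_j,s_{j+1}]}F_X\le C\eta^2 .
\end{equation}

\begin{lem}\label{reg}
The following hold for small $\eta$.
\begin{enumerate}
\item If $1+2\e_0\le\ell\le1+8\e_0$ and $F_X\le\ell$ at a mark, then $F_X\le\ell+C\eta$ at all later times.
\item If $F_X\le1+3\e_0$ on $[t_0-2\theta^2,t_0-\theta^2]$, then the flow is regular in $P(X,c\theta)$ with $|A|\le C/\theta$. Every active cell whose support meets this set has scale at least $c\theta$.
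\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{slow}, a slow stage contains a time at which the slice is a cyclic integral varifold with $\tau\int|\phi_X|^2\rho_X\le C\eta^2$. As $\eta\to0$, such slices subconverge after rescaling to nonflat elements of $\cS$. Hence $F_X>1+9\e_0$ throughout every slow stage.

By \eqref{crude}, $F_X\le\ell':=\ell+C\eta$ at the end of the current stage. A later stage $i$ with $F_X(s_i)\le\ell'<F_X(s_{i+1})$ would be slow, which is impossible. Now apply \eqref{crude} in each stage.

(2) For $X'\in P(X,c'\theta)$ with $c'$ small, the entropy bound gives $F_{X'}\le1+4\e_0$ on the given interval. This interval contains a mark of $X'$, so $F_{X'}\le1+5\e_0$ afterwards. By (A3), no active cell of scale less than $c''\theta$ has support meeting $P(X,c'\theta/2)$. So a smaller parabolic ball contains at most one adjustment time, and all its points are regular.

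If it contains no adjustment, apply White's theorem. If it contains one, use (A1) up to that time, pseudolocality for a definite time afterwards, and then White's theorem.
\end{proof}

\begin{lem}\label{cpt}
Take adjusted flows with $\eta_i\to0$, and rescale them parabolically about centers $X_i$ by arbitrary factors. Let $I\subset(-\infty,0)$ be an open interval. Suppose that each compact subinterval of $I$ is covered, for large $i$, by stages of $X_i$ without flat times. Then a subsequence converges on $I$ to a Brakke flow of entropy at most $\Pi$. Near regular points of the limit, the convergence is smooth on either side of each adjustment time.
\end{lem}

\begin{proof}
A compact subinterval meets at most two stages, and on each of them $\cD_{X_i}\le C$ by Lemma \ref{jump}. So $\iint H^2$ is locally bounded.

Consider the active cells whose supports meet a given compact set. Their rescaled scales $r$ are bounded, since there are no flat times. The sum of the numbers $r^n$ is bounded as well: use (A2) for the small cells, and note that there are boundedly many others. Each cell changes the integral of a fixed test function by $O(\eta_ir^n)$. Thus Brakke's inequality holds up to errors $O(\eta_i)$. The proof of the compactness theorem \cite{Il,W2} now gives a cyclic integral limit satisfying Brakke's inequality.

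At a point where the limit has density at most $1$, Lemma \ref{reg}(2) applies for large $i$ with a fixed $\theta$. Near that point the curvatures are bounded and the adjustments tend smoothly to the identity. This gives unit regularity and smooth convergence.
\end{proof}

\subsection{Choice of the labels}
Let $\dd$ be a metric for weak convergence on the compact space of Radon measures of entropy at most $\Pi$. Fix $\delta>0$ such that each $\cC_k\subset\cS$ has distance more than $2\delta$ from the rest of $\cS\cup\{0\}$. Let $\tilde\mu_\tau$ be the slice at time $t_0-\tau$, translated by $-y$ and dilated by $\tau^{-1/2}$. Put
\[
\dd^k_X(\theta)=\int_1^2\dd(\tilde\mu_{s\theta^2},\cC_k)\,ds ,
\]
which is continuous in $\theta$.

Call stage $j$ of $X$ \emph{bad} if it is slow and $\dd^k_X(r_j)>\delta$ for every $k$. We assign a bad stage to the cell $(q,s_j+r_j^2,r_j)$ with $y\in q+[0,r_j)^{n+1}$.

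Now fix a cell $(q,t,r)$ and an adjusted flow up to time $t^-$. Let $\cI$ be the set of cells $(q',t',r)$ with $t'\in\{t,t+r^2\}$ and $|q'-q|\le r\log N$. Call a labeling $\omega\in\Omega^{\cI}$ \emph{dangerous} if some continuation, as an adjusted flow with these labels on $\cI$ and any labels elsewhere, has a bad stage assigned to $(q,t,r)$. The following is the main estimate.

\begin{prop}\label{count}
There is $C_1=C_1(n,\Pi)$ such that, if $N$ is large and $\eta\le\eta(n,\Pi,N)$, the proportion of dangerous labelings is at most $C_1/N$.
\end{prop}

\begin{proof}
Fix $N$. Take any sequence $\eta_i\to0$, with corresponding flows and cells, and rescale each cell to $(0,0,1)$. After passing to a subsequence, the set $B\subset\Omega^{\cI}$ of dangerous labelings does not depend on $i$. It suffices to bound its proportion by $C_1/N$.

For each $\omega\in B$ and each $i$, choose a continuation and a center $X_i^\omega$ as in the definition. Since $B$ is finite, we may pass to subsequences for all $\omega$ at once. In particular we assume that $X_i^\omega\to X^\omega=(y^\omega,t^\omega)\in Q\times[1,2]$, and that the label of each cell of scale $1$ is eventually constant.

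\emph{Step 1: the limit shrinker.} By \eqref{slow} and Lemma \ref{cpt}, the continuations converge on $(-1,t^\omega)$ to a flow on which $F_{X^\omega}$ is constant. This flow is $y^\omega+\sqrt{t^\omega-t}\,\Sigma^\omega$, and $\Sigma^\omega\in\cN$ because the stage is bad.

For $t<0$ the flows do not depend on $\omega$. Subtracting the equations $S_{X^\omega}=0$ and $S_{X^{\omega'}}=0$ gives
\[
2(t^\omega-t^{\omega'})H+\langle y^\omega-y^{\omega'},\nu\rangle=0 .
\]
The two terms belong to different eigenvalues of $L$, so both vanish. Also $H\not\equiv0$. Hence $t^\omega=t_0$ and $\Sigma^\omega=\Sigma=\Sigma_0\times V$ are independent of $\omega$, and all the points $y^\omega$ lie in one translate $V'$ of $V$. Let $v$ and $l_0,\dots,l_m$ be given by Lemma \ref{fields} for $\Sigma$, one of the points $y^\omega$, and $\tau=t_0$.

For large $i$, the only adjustments meeting a given compact subset of $\{-1<t<t_0\}$ have scale $1$. Smaller ones are excluded by Lemma \ref{reg}(2), and larger ones would give flat times. They occur at time $0$, and also at time $1$ if $t_0>1$. Their weights converge to those of the limit flow, which do not depend on $\omega$. The limit weight of the cell $(0,0,1)$ is $1$. For these times $k$, let
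\[
u_k=\sum_{\text{cells }(q,k,1)}a\sum_l\omega_l\,\langle Y_l(\cdot-q),\nu\rangle
\]
be the limit of the normal displacement divided by $\eta_i$.

\emph{Step 2: the linearized equation.} Fix $\omega$ and write $y=y^\omega$. By \eqref{slow} the functions $\psi_i^\omega=S_{X_i^\omega}/\eta_i$ are locally bounded in $L^2$, and they solve \eqref{S} between adjustments. The first variation of $S_X$ under a normal displacement $u$ is
\[
-2\tau(\Delta u+|A|^2u)-u+\langle x-y,\nabla u\rangle .
\]
The tangential displacement and the higher order terms change $S_{X_i^\omega}$ by $O(\eta_i^2)$. By local parabolic estimates, $\psi_i^\omega$ subconverges to a function $\psi^\omega$, locally smoothly up to the adjustment times from both sides. In the variable $\sigma=-\log(t_0-t)$, the function $w=(\psi^\omega)^y$ on $\Sigma$ satisfies
\begin{equation}\label{lin}
\partial_\sigma w=Lw-2\sum_k\delta_{\sigma_k}Lu_k^y,\qquad\int_{\sigma_{-1}}^\infty\|w\|^2\,d\sigma\le C,
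\end{equation}
where $\sigma_k=-\log(t_0-k)$ and $\delta_{\sigma_k}$ is a Dirac mass. By (A1), $Lu_k^y$ grows at most linearly, so it lies in $L^2$.

\emph{Step 3: $m+1$ equations.} Put
\[
v_\beta(\sigma)=\big(e^{-(\sigma-\sigma_0)(L_0-d_\beta)}v\big)h_\beta,\qquad0\le\beta\le m .
\]
Then $\partial_\sigma v_\beta=-Lv_\beta$, and $\|v_\beta(\sigma)\|\le Ce^{-\sigma/2}$ for $\sigma\ge\sigma_{-1}$. By Lemma \ref{shr}(2), $C_c^\infty$ is dense in the maximal domain of $L$ for the graph norm. So we may test \eqref{lin} with $v_\beta$. It follows that $\langle w,v_\beta\rangle$ agrees almost everywhere with a step function. This function is integrable, so it vanishes after its last jump. Therefore
\begin{equation}\label{eqs}
\langle w,v_\beta\rangle(\sigma)=2\sum_k\langle Lu_k^y,v_\beta(\sigma_k)\rangle\qquad\text{for almost every }\sigma<\sigma_0 .
\end{equation}

We examine how both sides depend on $y\in Q\cap V'$. When they are written as integrals over the unrescaled limit flow, $y$ enters only through polynomial factors and the Gaussian. By Cauchy--Schwarz, the contribution of a cell $(q,k,1)$ to the right side and its derivative in $y$ are at most $Ce^{-c|q|^2}$. This is uniform even if $t_0-1$ is small: when $0<t_0-1<\tau_0$, the cells $(q,1,1)$ with $|q|\le35R$ have limit weight zero, because time $1$ is not flat. For large $N$ the cells outside $\cI$ contribute at most $N^{-2}$ in total.

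Let $\mathcal H$ be the $L^2$ space of the limit flow over $-\frac12\le t\le-\frac14$ with weight
\[
\exp\Big(-\frac{\operatorname{dist}(x,V')^2}{4\tau}-\frac{|\pi_Vx|^2}{3\tau}\Big),
\]
where $\pi_V$ is the orthogonal projection to $V$. Since $\frac13>\frac14$, we have $\|\psi^\omega\|_{\mathcal H}\le C$. Averaging the left side of \eqref{eqs} over this time interval defines a linear map $T_y:\mathcal H\to\R^{m+1}$. Since $\frac13<\frac12$, it is bounded and Lipschitz in $y$, with uniform constants. It vanishes on the space $E$ spanned by $H$ and the functions $\langle e,\nu\rangle$, because $v$ is orthogonal to the eigenfunctions of $L_0$ with eigenvalues $1$ and $\frac12$. Thus
\begin{equation}\label{key}
\big|T_{y^\omega}[\psi^\omega]-G(y^\omega)\,\omega\big|\le N^{-2}\qquad\text{for all }\omega\in B .
\end{equation}
Here $[\psi^\omega]\in\mathcal H/E$, and $G(y)$ is a linear map, independent of $\omega$, which collects the cells in $\cI$. For every labeling, $y\mapsto G(y)\omega$ is $C$-Lipschitz.

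\emph{Step 4: $m$ unknowns.} We claim that the points
\[
p^\omega=(y^\omega,[\psi^\omega])\in V'\times\mathcal H/E,\qquad\omega\in B,
\]
lie in an affine subspace of dimension at most $m$. Take any $m+2$ of them. For each $i$, choose a unit vector of coefficients $c_i^\omega$ with $\sum c_i^\omega=0$ and $\sum c_i^\omega\pi_Vy_i^\omega=0$, where $y_i^\omega$ is the spatial part of $X_i^\omega$. For $t<0$ the functions $\psi^\omega_i$ live on the same flow, and $S_X$ is affine in $X$. Hence
\[
\sum c_i^\omega\psi_i^\omega=\alpha_iH+\langle e_i,\nu\rangle\qquad\text{for some }\alpha_i\in\R,\ e_i\perp V .
\]
The left side is locally bounded. On the limit flow, the map $(\alpha,e)\mapsto\alpha H+\langle e,\nu\rangle$ is injective on $\R\times V^\perp$. So $(\alpha_i,e_i)$ is bounded. A subsequential limit gives a nontrivial relation $\sum c^\omega p^\omega=0$ with $\sum c^\omega=0$, which proves the claim.

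\emph{Step 5: the count.} Partition $\Omega^{\cI}$ into classes of $N^{m+1}$ labelings, which agree except in the coordinates $l_0,\dots,l_m$ of the cell $(0,0,1)$. Let $\omega\ne\omega'$ be dangerous labelings in the same class. Lemma \ref{fields} and \eqref{key} give
\[
\frac cN\le|G(y^\omega)(\omega-\omega')|\le C|p^\omega-p^{\omega'}|+\frac2{N^2}.
\]
For large $N$, the points $p^\omega$ of one class are therefore $c/N$-separated. They lie in a ball of radius $C$ in an affine space of dimension at most $m$. So each class contains at most $C_1N^m$ dangerous labelings.
\end{proof}

\begin{cor}\label{labels}
For suitable $N$ and small $\eta$, the labels at each time $t$ can be chosen, knowing only the flow up to $t^-$, so that the adjusted flow has no bad stage.
\end{cor}

\begin{proof}
Treat each scale $r$ separately, and put $p=C_1/N$. We choose the labels at time $t$ so that:
\begin{enumerate}
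\item for each cell at time $t-r^2$, the labeling is not dangerous;
\item for each cell at time $t$, the labeling is dangerous with probability at most $\sqrt p$, if the labels at time $t+r^2$ are chosen independently and uniformly.
\end{enumerate}
Choose the labels at time $t$ at random. For a given cell, (1) fails with probability at most $\sqrt p$, by (2) at the previous time. The same bound holds for (2), by Proposition \ref{count} and Markov's inequality.

Only finitely many of these events are nonempty, since the flow has compact support. Each is independent of the family of all but $C(\log N)^{n+1}$ of the others. Fix $N$ with $4C(\log N)^{n+1}\sqrt p\le1$. By the Lov\'asz local lemma \cite{EL}, some choice of labels avoids all the events.
\end{proof}

\subsection{Entropy and singularities of flows without bad stages}

\begin{lem}\label{persist}
Consider flows of entropy at most $\Pi$ and points $X_i$ whose tangent flows lie in $\cS$ and are not cylinders. Suppose that the rescalings about $X_i$ at scales $\theta_i$ converge on $(-\infty,0)$ to a shrinking cylinder, and that every sequence of rescalings at smaller scales subconverges to a Brakke flow. Then one of these limits is a model flow with density at most $1$ at the origin.
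\end{lem}

\begin{proof}
Pass to a subsequence and to smaller scales so that the limit cylinder lies in $\cC_k$ with $k$ as large as possible. For each $i$ we have $\liminf_{\theta\to0}\dd^k_{X_i}(\theta)\ge2\delta$. So there is a largest $\theta_i'<\theta_i$ with $\dd_{X_i}^k(\theta_i')=\delta$, and $\theta_i'/\theta_i\to0$.

A limit at the scales $\theta_i'$ has $\dd^k(1)=\delta$ and $\dd^k(\theta)\le\delta$ for $\theta\ge1$. Its tangent flows at $-\infty$ therefore lie in $\cC_k$, and it is a model flow by Theorem \ref{BL}.

If its density at the origin exceeded $1$, it would have a tangent flow in some $\cC_{k'}$ there. Monotonicity gives $k'\ge k$. A diagonal argument and the choice of $k$ give $k'\le k$. The limit would then be self-similar, contradicting $\dd^k(1)=\delta$.
\end{proof}

\begin{prop}\label{good}
For small $\eta$, an adjusted flow without bad stages satisfies $\lambda(\mu_t)\le\lambda(M)+\e/2$ and conclusion (3) of Theorem \ref{main}.
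\end{prop}

\begin{proof}
Consider a slow stage $j$ of a center $X$. By \eqref{slow} and Lemma \ref{cpt}, as $\eta\to0$ the rescalings at scales $\theta\in[2r_{j+1},r_j]$ subconverge on $(-2,-1)$ to shrinkers. Hence $\dd^k_X(\theta)$ is either $o(1)$ or at least $2\delta-o(1)$. The stage is not bad and $\dd_X^k$ is continuous, so there is $k$ with
\begin{equation}\label{cyl}
\dd_X^k=o(1)\ \text{ on }[2r_{j+1},r_j],\qquad F_X=\Lambda_k+o(1)\ \text{ on }[s_j,s_{j+1}].
\end{equation}

Choose $\ell\in[\lambda(M)+\e/8,\lambda(M)+\e/4]$ at distance at least $\e/20n$ from every $\Lambda_k$. By \eqref{crude}, $F_X(s_1)\le\ell$. A stage with $F_X(s_j)\le\ell<F_X(s_{j+1})$ would be slow and would contradict \eqref{cyl}. So $F_X(s_j)\le\ell$ for all $j$, and \eqref{crude} gives the entropy bound.

Suppose (3) fails along a sequence $\eta_i\to0$ at points $X_i$. Each $X_i$ is then a noncylindrical singularity, or a regular point with $|A|\ge1/r_{J+1}$ and no $\e$-canonical neighborhood.

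The point $X_i$ has no flat time, and $F_{X_i}(s_j)>1+2\e_0$ for all $j$. Otherwise Lemma \ref{reg} would apply with $\theta^2=\tau_0r^2$ or with $\theta=r_J$, and $X_i$ would be regular with $|A|\le C/r_J$. Since $1<F_{X_i}(s_j)<2$ and $(J-1)\eta^2>1$, some stage $j$ is slow.

By \eqref{cyl} and Lemma \ref{cpt}, Lemma \ref{persist} applies with $\theta_i=\sqrt{r_jr_{j+1}}$. It gives scales $\theta_i'$ at which the flows converge to a model flow with density at most $1$ at the origin. By Lemma \ref{reg}(2), $X_i$ is regular and $|A|(X_i)\le C/\theta_i'$.

We are therefore in the second case, and $\theta_i'\le C\eta_ir_J$. After rescaling, no adjustment meets a given compact subset of $\{t\le0\}$ for large $i$. Indeed, one before time $0$ would give a flat time, and one at time $0$ would bound $|A|(X_i)$ by (A1). By White's theorem, the origin is a regular point on the model. So the model is smooth up to time $0$, and the convergence is locally smooth on $\{t\le0\}$. Thus $X_i$ has an $\e$-canonical neighborhood for large $i$, a contradiction.
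\end{proof}

\subsection{Existence of the flow}
Let $t_k=kr_*^2$. By induction on $k$ we construct an adjusted flow $\mu$ on $[0,t_k^-]$, labeled as in Corollary \ref{labels}, together with flows $M^i_t$ on the same interval such that:
\begin{itemize}
\item $M^i$ is smooth at the times $t_l$, $l\le k$. For $l<k$ it is moved at time $t_l$ by $\Phi_{t_l}$, and then by a perturbation of size at most $1/i$ in $C^2$.
\item Between these times, $M^i$ is a Brakke flow with finitely many singular points, all spherical or nondegenerate cylindrical.
\item $M^i\to\mu$, and $\limsup_i\sup_t\lambda(M^i_t)\le\lambda(M)+\e/2$.
\end{itemize}
For $k=0$ take $M^i_{0^-}=M$ and $\Phi_0=\mathrm{id}$.

Given these objects, choose the labels at time $t_k$ and apply $\Phi=\Phi_{t_k}$. Since $\Phi$ is $(1+C\eta)$-bi-Lipschitz, $\lambda(\mu_{t_k})\le(1+C\eta)\lambda(\mu_{t_k^-})\le\Pi$. Proposition \ref{good} improves this to $\lambda(M)+\e/2$.

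By White's theorem, $M^i_{t_k^-}$ converges smoothly near the regular points of $\mu$, which include the support of $\Phi$. So $\Phi(M^i_{t_k^-})\to\mu_{t_k}$. These hypersurfaces also satisfy the asymptotic entropy bound. At scales bounded below, their Gaussian areas converge to those of $\mu_{t_k}$. At scales tending to zero, the Gaussian areas are at most $1+o(1)$ near the support of $\Phi$, and elsewhere $\Phi$ changes them by $o(1)$.

Continue $M^i$ by a Brakke flow from $\Phi(M^i_{t_k^-})$, and take a subsequential limit. The limit is smooth up to time $t_k$ near the regular points of that slice. It therefore extends $\mu$ to an adjusted flow on $[0,t_{k+1}^-]$. By Corollary \ref{labels} and Proposition \ref{good}, its singularities are cylindrical.

For large $i$ the singularities of $M^i$ in $[t_k,t_{k+1}]$ are cylindrical as well. Otherwise, noncylindrical singular points $X_i$ would converge to a singular point $X$ of $\mu$. Near $X$ there are no adjustments, so the $M^i$ are Brakke flows there. At scales tending to zero slowly enough, their rescalings about $X_i$ converge to a cylinder. Lemma \ref{persist} and White's theorem then show that $X_i$ is regular, a contradiction.

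Apply Theorem \ref{DHS} to each $M^i$ on $[t_k,t_{k+1}]$, with a perturbation so small that the entropy changes by at most $1/i$. Take a subsequential limit of the perturbed flows as the extension of $\mu$. As before it is an adjusted flow. This completes the induction.

Each active cell changes the area by at most $C\eta r^n$. By (A2), the bounded overlap of the sets $U$ and Brakke's inequality, it follows for small $\eta$ that
\begin{equation}\label{area}
\sum_{\text{active cells}}r^n\le C\,\mathrm{Area}(M).
\end{equation}
So only finitely many cells are active. After the last one, $\mu$ is a compact Brakke flow, and it becomes empty in finite time. By Proposition \ref{good}, $\mu$ satisfies (1)--(3). Finally take $t_k$ beyond the extinction time. For large $i$ the slice $M^i_{t_k^-}$ is empty, and $M^i$ is the required flow with surgery. This proves Theorem \ref{main}. \qed

\section{Application to Isotopy Classes: Proof of Theorem 1.3.}

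Suppose $M$ is isotopic to a hypersurface of entropy less than $\min\{\Lambda_{n-h(M)},\Theta_n\}$. Run the flow with surgery from it, with $\e$ small. Each singularity $S^k\times\R^{n-k}$ has $\Lambda_k<\Lambda_{n-h(M)}$, so $n-k<h(M)$. Theorem \ref{BSW}, applied between consecutive times in $r_*^2\Z$, builds $M$ from handles of index less than $h(M)$. This contradicts the definition of $h(M)$.

It remains to show that $\lambda_{\inf}(M)\le\Lambda_{n-h(M)}$ when $h(M)\le n-1$. This follows by induction on the number of handles from the next lemma. Its proof is a slow version of the bending construction of Gromov and Lawson \cite{GL}.

\begin{lem}
If $N'$ is obtained from $N$ by attaching an $h$-handle, $h\le n-1$, then $\lambda_{\inf}(N')\le\max\{\lambda(N),\Lambda_{n-h}\}$.
\end{lem}

\begin{proof}
Let $k=n-h$. If $h=0$, let $N_\e$ be the union of $N$ and a round sphere of radius $\e$ about the point $D$. Otherwise isotope $D$ to meet $N$ orthogonally, and extend it to a slightly larger disc $\hat D$. Choose a tubular neighborhood $\Psi:\hat D\times B\to\R^{n+1}$, where $B\subset\R^{k+1}$ is a small ball, such that $\Psi^{-1}(N)=\partial D\times B$ and $d\Psi$ is isometric along $\hat D\times\{0\}$.

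Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$. Define a curve $\Gamma_\e=(\varrho(u),z(u))$ by
\[
\varrho'=-\varrho\cos\vartheta(\e u),\qquad z'=\varrho\sin\vartheta(\e u),\qquad(\varrho,z)(0)=(\e^2,0).
\]
It is monotone in both coordinates and has curvature at most $C\e/\varrho$. It lies in $\{z=0\}$ for $\varrho\ge\e^2$, and it is vertical for $z\ge\e$. Form $N_\e$ from $N$ by replacing $\Psi(\partial D\times B)$ with
\[
\Psi\big\{(p,x)\in D\times B:\ (|x|,\operatorname{dist}(p,\partial D))\in\Gamma_\e\big\}.
\]
Then $N_\e$ is isotopic to $N'$. Its area ratios are uniformly bounded, and $N_\e\to N$ as measures when $\e\to0$.

Take $\e_i\to0$ and any sequence of Gaussians. If their scales are bounded below, the Gaussian areas are at most $\lambda(N)+o(1)$. If the scales tend to zero, rescale. If the centers stay away from $D$, the limit is a hyperplane or empty. Otherwise the rescaled hypersurfaces are asymptotic to $\R^{h-1}$ times rescalings of the hypersurface of revolution of $\Gamma_{\e_i}$ in $\R^{k+2}$, or are round spheres if $h=0$.

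By monotonicity, the rescaled curve meets each coordinate rectangle in a single arc of bounded length. Hence no area concentrates on the axis. Away from the axis the curvature of the curve tends to zero. So the limit is empty, a hyperplane, a cylinder $S^k\times\R^h$, or the product of $\R^{h-1}$ with a round cone over $S^k$, with multiplicity one. By Lemma \ref{cone}, its entropy is at most $\Lambda_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{necks}]
If $M$ is not round, a small isotopy lowers its entropy \cite{CM}: use the flow itself if $M$ is not a shrinker, and instability if it is. By \eqref{theta} and Theorem \ref{iso}, $h(M)\le1$. Since $M$ is orientable, it is diffeomorphic to $S^n$ or to a connected sum of copies of $S^{n-1}\times S^1$.

In the first case, every $1$-handle joins two different components. We show by induction that every component bounds smooth balls on both sides in $S^{n+1}$. When a handle joins two components, their sides away from the handle are disjoint balls. The new component bounds their boundary connected sum, which is a ball. By the disc theorem \cite{Pa} its other side is a ball too. Thus $M$ bounds a smooth ball in $\R^{n+1}$, and the disc theorem gives the isotopy.
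\end{proof}

\section{Concluding Remarks.}

The flows of Theorem \ref{main} approximate mean curvature flow. By \eqref{area} and the proof of Lemma \ref{cpt}, they subconverge as $\e\to0$ to a Brakke flow starting from $M$.

Two stronger statements are not proved here. The first is Theorem \ref{main} without an entropy bound. At the level $\Theta_n$ singular shrinkers appear. On their regular part $L$ need not be essentially self-adjoint, so \eqref{lin} no longer implies \eqref{eqs}. Static cones also lose no area, which we used in (A2).

The second is that a perturbation of the initial hypersurface alone suffices, as Huisken's genericity conjecture predicts and as \cite{CMS} proves in our entropy range for $n\le5$. Our adjustments are made at later times. They are small relative to the curvature scale at which they act, but they are not small in the unscaled $C^2$ norm.

\appendix
\section{The entropy of round cones}

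\begin{lem}\label{cone}
For $k\ge1$ and $0<\alpha\le\pi/2$, the cone $\{(s\sin\alpha\;\xi,\,s\cos\alpha):s>0,\ \xi\in S^k\}\subset\R^{k+1}\times\R$ has entropy at most $\Lambda_k$.
\end{lem}

\begin{proof}
By scaling, it suffices to consider a Gaussian with $\tau=\frac12$ and center $(y,z)$. Put
\[
g(\xi)=\langle\xi,y\rangle\sin\alpha+z\cos\alpha,\qquad\sqrt k\,\beta(\xi)=\sqrt{k+|y|^2}-\langle\xi,y\rangle .
\]
The function $\beta^{-k}$ is the Jacobian of a conformal diffeomorphism of $S^k$, so its mean is $1$. The inequality $u\le e^{u-1}$ gives $x^k\le k^{k/2}\beta^{-k}e^{\sqrt k\beta x-k}$ for $x\ge0$. The number
\[
w=g+\sqrt k\,\beta\sin\alpha=z\cos\alpha+\sqrt{k+|y|^2}\,\sin\alpha
\]
does not depend on $\xi$, and $w^2\le k+|y|^2+z^2$. Hence the Gaussian area is
\begin{align*}
&(2\pi)^{-\frac{k+1}2}\int_{S^k}\int_0^\infty(s\sin\alpha)^k\,e^{-\frac{s^2}2+sg-\frac{|y|^2+z^2}2}\,ds\,d\xi\\
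&\qquad\le\frac{\Lambda_k}{\sqrt{2\pi}}\int_{\R}e^{-\frac{s^2}2+sw-\frac{k+|y|^2+z^2}2}\,ds=\Lambda_k\,e^{\frac12(w^2-k-|y|^2-z^2)}\le\Lambda_k .\qedhere
\end{align*}
\end{proof}

\end{document}
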